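\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathrm N}\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}\newcommand{\fz}{\mathfrak z}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\bh}{\mathbf h}

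\title{Manin's conjecture for Cayley's cubic surface\\ over number fields and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Manin--Peyre conjecture for Cayley's four-nodal cubic surface over every number field and for every anticanonical height. We also show that the rational points and their normalised multi-heights are jointly equidistributed. This extends Zhao's recent theorem, which concerns the field $\Q$ and the maximum height. The main step is an estimate of Bombieri--Vinogradov type, with level $1/4$, on a toric quartic del Pezzo surface.
\end{abstract}

\section{Introduction}

For a split cubic surface with at worst rational double points over a number field $K$, the conjecture of Manin \cite{FMT} and Peyre \cite{Pe95} reads
\[
\mathcal N(B):=\#\{x\in U(K):H(x)\le B\}\sim c\,B(\log B)^{r-1}\qquad(B\to\infty).
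\]
Here $U$ is the complement of the lines, $H$ is an anticanonical height, and $r$ is the Picard rank of the minimal desingularisation $X$. The constant $c$ is the volume $\alpha(X)$ of a polytope times a Tamagawa number. We consider Cayley's surface
\[
S:\quad x_2x_3x_4+x_1x_3x_4+x_1x_2x_4+x_1x_2x_3=0,
\]
that is, $1/x_1+1/x_2+1/x_3+1/x_4=0$. It has four nodes and nine lines, and $r=7$.

For $K=\Q$ and the maximum height, Heath-Brown \cite{HB} proved that $\mathcal N(B)\asymp B(\log B)^6$, and Zhao \cite{Zh} recently obtained the conjectured asymptotic formula. Both work on the universal torsor.

Much less is known over other fields. The toric cubic surface is covered by \cite{BT} and \cite{Fr}. Derenthal and Frei \cite{DF} treat the cubic surface of type $\mathbf E_6$ over imaginary quadratic fields. Over arbitrary number fields, the torsor method has been applied to a singular quartic surface \cite{FP}, and to the split quintic surface, for which Bernert, Derenthal and Wilsch \cite{BDW} prove equidistribution. The automorphism group of $S$ is finite, so results on equivariant compactifications do not apply to it. We know of no cubic surface with finite automorphism group for which the literature contains a proof of the conjecture over a number field other than $\Q$.

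We prove the conjecture for $S$ over every $K$ and for every $H$. The map
\begin{equation}\label{param}
t=(t_1,t_2)\longmapsto(t_1-1:t_1^{-1}-1:1-t_2:1-t_2^{-1})
\end{equation}
identifies $U$ with the subset of $T:=\mathbb G_m^2$ where $t_1$, $t_2$, $t_1t_2$ and $t_1/t_2$ all differ from $1$. Its inverse is $t_1=-x_1/x_2$, $t_2=-x_3/x_4$.

For a place $w$ of $K$, let $|\cdot|_w$ be the module of $K_w$. If $w$ is finite, with residue field of size $q_w$, we put $\lambda_w:=1-1/q_w$ and give $\mathcal O_w$ volume $1$. If $w$ is infinite, we put $\lambda_w:=1$ and use Lebesgue measure, doubled when $w$ is complex. The heights attached to adelic metrics on $-K_X$ are the products $H=\prod_wH_w$, where
\[
H_w(t):=F_w(t)\max\big(|t_1^{\pm1}-1|_w,\ |t_2^{\pm1}-1|_w\big)
\]
and the functions $F_w:X(K_w)\to\R_{>0}$ are continuous and almost all equal to $1$. Peyre's measure on the adelic space $X(\A)$ is
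\[
\omega:=\frac{\kappa^7}{|d_K|}\prod_w\lambda_w^7\,\omega_w,\qquad
\omega_w:=\frac{dt_1\,dt_2}{|t_1t_2|_wH_w(t)},
\]
where $d_K$ is the discriminant of $K$ and $\kappa$ is the residue of $\zeta_K$ at $1$. If $w$ is finite and $F_w=1$, the total mass of $\omega_w$ is $1+7/q_w+1/q_w^2$.

\begin{theorem}\label{main}
For every number field $K$ and every height $H$ as above, we have
\[
\mathcal N(B)\sim\frac{\omega(X(\A))}{1920}\,B(\log B)^6\qquad(B\to\infty).
\]
\end{theorem}

This is the predicted constant, since $\alpha(X)=1/(120\cdot2^4)$ by \cite[Theorem~1.3 and Table~1]{DJT}.

We obtain a more precise result, in the spirit of Peyre's proposal \cite{Pe18} to consider all heights together. Put $\cV:=\operatorname{Hom}(\operatorname{Pic}X,\R)$. Logarithmic Weil heights for a basis of $\operatorname{Pic}X$ define a map $\bh:X(K)\to\cV$. Let $\cP$ be the polytope of those $u\in\cV$ which are non-negative on effective classes and satisfy $u(-K_X)=1$. We give it the Leray measure $dz$, whose total mass is $\alpha(X)$.

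\begin{theorem}\label{equi}
Let $\Phi$ be continuous on $X(\A)$, and let $\Psi$ be bounded and continuous on $\cV$. Then
\[
\lim_{B\to\infty}\frac1{B(\log B)^6}\sum_{\substack{x\in U(K)\\H(x)\le B}}\Phi(x)\,\Psi\Big(\frac{\bh(x)}{\log B}\Big)
=\int_{X(\A)}\Phi\,d\omega\int_{\cP}\Psi\,dz.
\]
\end{theorem}

For example, with the maximum height, the proportion of points that reduce to a node modulo a prime of norm $q$ tends to $4(q+1)/(q^2+7q+1)$. Theorem~\ref{equi} goes beyond the main theorem of \cite{Zh} even for $K=\Q$. We do not give a rate of convergence.

Let us describe the method. The surface $X$ is the blow-up of a toric surface $X_0$ of degree four at the point $t=(1,1)$. Consequently $H(t)\asymp P/V$, where $P$ is the anticanonical height of $t$ on $X_0$ and $V$ is the norm of the greatest common divisor of $t_1-1$ and $t_2-1$. The exceptional curve is one of the three lines of $S$ that avoid the nodes. These lines are permuted by automorphisms, and the product of the three associated heights is $\asymp H$. We may therefore suppose that $V\ll H^{1/3}$, that is,
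\[
V\ll P^{1/4}.
\]

We detect the congruence $t_1\equiv t_2\equiv1$ by pairs of Hecke characters, using the adelic Poisson formula of Batyrev and Tschinkel \cite{BT}. This leads to the averages of
\[
\big|L(\tfrac12,\chi_1)L(\tfrac12,\chi_2)L(\tfrac12,\chi_1\chi_2)L(\tfrac12,\chi_1\overline\chi_2)\big|^2.
\]
The Cauchy--Schwarz inequality separates the characters and leaves only fourth moments. We obtain an error of size $VP^{1/2+\eps}$ against a main term of size $P/V$ (Lemma~\ref{BV}). This suffices for $V\le P^{1/4-\eta}$, which is the range supplied by the symmetry, apart from a neighbourhood of its boundary.

That neighbourhood requires an upper bound with the correct power of $\log B$ (Lemma~\ref{box}). Its two cases correspond to the equations in Lemmas~3 and~4 of \cite{HB}. We take from Heath-Brown the switch to a complementary divisor and the averaging of the number of roots of a quadratic congruence. Over $\Q$, the selection of the largest variables and the extra divisibility condition in our first case appear in \cite[\S2]{Zh}. Zhao also chooses the smallest of the three moduli, and uses moments of character sums within his lattice point count. To work over any number field, we allow the infinite places to divide our divisors.

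Section~2 collects the auxiliary estimates, which the reader may consult as they are needed. The upper bounds are proved in Section~3, the asymptotic estimates in Section~4, and the theorems in Section~5.

\section{Technical lemmas}

We put $n:=[K:\Q]$. Implied constants may depend on $K$, $H$, $\eps$ and any fixed test functions. The value of $\eps>0$ may change from line to line.

\subsection{Divisors and points of the projective line}

Put $q_w:=2$ for infinite $w$. A \emph{divisor} is a finite formal product $\fa=\prod_ww^{a_w}$ over all places, with $a_w\in\Z$. We write
\[
\N\fa:=\prod_wq_w^{a_w},\qquad\|\fa\|:=\prod_wq_w^{|a_w|}.
\]
Ideals are the effective divisors supported at finite places. There are $O(Y/\N\fk)$ effective divisors of norm at most $Y$ that are divisible by a given effective divisor $\fk$.

For $x\in K^*$, let $\nu_w(x)$ be $-\log|x|_w/\log q_w$ rounded towards zero, and put $(x):=\prod w^{\nu_w(x)}$. The numerator and denominator of $(x)$ both have norm $\asymp h(x):=\prod_w\max(1,|x|_w)$. Given an effective divisor $\fv$ and elements $\xi_w\in K_w^*$, we write $x\equiv\xi\pmod\fv$ if $|x/\xi_w-1|_w\le q_w^{-v_w}$ for every $w\mid\fv$.

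\begin{lemma}\label{line}
Uniformly in $\fc$, $\fv$, $\xi$ and $A>0$, we have
\[
\#\{x\in K^*:\ \|(x)\fc^{-1}\|\le A,\ x\equiv\xi\ (\mathrm{mod}\ \fv)\}\ll1+A/\N\fv.
\]
\end{lemma}

\begin{proof}
For $w\nmid\fv$, choose $\xi_w$ with $|\xi_w|_w=q_w^{-c_w}$ and put $M_w(a,b):=(a/\xi_w,b)$. For $w\mid\fv$, choose $\pi_w$ with $|\pi_w|_w=q_w^{-v_w}$ and put $M_w(a,b):=((a/\xi_w-b)/\pi_w,b)$. With $D:=\prod_w|\xi_w|_w^{-1}$, we have $\prod_w|\det M_w|_w=D\,\N\fv$.

If $x$ is counted, then $\prod_{w\mid\fv}|x/\xi_w|_w\asymp1$. Using maximum norms and the product formula, we get
\[
\prod_w|M_w(x,1)|_w=\prod_{w\nmid\fv}\max(1,|x/\xi_w|_w)\ll(DA)^{1/2}.
\]
The group of idele classes of norm one is compact. Hence some non-zero multiple of $(x,1)$ lies in $\Gamma\cap\mathcal B$, where $\Gamma\subset K^2$ is the lattice defined by $|M_wy|_w\le1$ at the finite places, and $\mathcal B\subset(K\otimes\R)^2$ is the convex body defined by $|M_wy|_w\le C(DA)^{[K_w:\R]/2n}$ at the infinite places. We have $\operatorname{vol}\mathcal B/\operatorname{covol}\Gamma\asymp A/\N\fv$.

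Suppose that at least two elements are counted. Multiplying the two corresponding vectors by an integral basis of $K$, we find $2n$ independent points of $\Gamma$ in a bounded dilate of $\mathcal B$. Minkowski's second theorem then gives $\#(\Gamma\cap\mathcal B)\ll A/\N\fv$.
\end{proof}

\subsection{Roots of quadratic congruences on average}

For $\theta\in K^*/K^{*2}$, let $\chi_\theta$ be the character of $K(\sqrt\theta)/K$. Put
\[
\varrho_\theta(\fg):=\prod_{\fp\mid\fg,\ \fp\nmid2\infty}(1+\chi_\theta(\fp)).
\]
Let $\Theta(\fa)$ be the set of classes $\theta$ with $\nu_\fp(\theta)\equiv a_\fp\pmod2$ at every finite place. It has $O(1)$ elements.

\begin{lemma}\label{roots}
Let $V,Y\ge2$, let $\fc$ be effective with $\N\fc\le Y^3$, and let each of $\fk_1,\fk_2$ be a non-negative power of a place. Summing over effective divisors, we have
\[
\sum_{\substack{\N\fn\le Y\\ \fk_1\mid\fn}}\ \sum_{\theta\in\Theta(\fc\fn)}\ \sum_{\substack{\N\fg\le V\\ \fk_2\mid\fg}}\varrho_\theta(\fg)
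\ll\frac{VY}{\N(\fk_1\fk_2)^{1/2}}\Big(1+\frac{\log V}{Y^{1/4}}\Big).
\]
\end{lemma}

\begin{proof}
Put $\Pi_\theta(y):=\prod_{\N\fp\le y}(1+\chi_\theta(\fp)/\N\fp)$. By the usual bound for non-negative multiplicative functions \cite[Theorem~III.3.5]{Te}, the sum of $\varrho_\theta$ over ideals of norm at most $y$ is $O(y\Pi_\theta(y))$. Mertens' theorem gives $\Pi_\theta(V/R)\ll\Pi_\theta(V)\log2R$ for $1\le R\le V$. On summing over the infinite part of $\fg/\fk_2$, we see that the inner sum is $O(V\,\N\fk_2^{-1/2}\,\Pi_\theta(V))$.

We claim that, with $\fa$ running over ideals,
\begin{equation}\label{second}
\sum_{\N\fa\le Y}\sum_{\theta\in\Theta(\fc\fa)}\Pi_\theta(V)^2\ll Y+Y^{1/2}(\log V)^2.
\end{equation}
This implies the lemma. Indeed, once the infinite part $\fn_\infty$ of $\fn/\fk_1$ is fixed, the finite part of $\fn$ takes $O(Y/\N(\fk_1\fn_\infty))$ values. We apply the Cauchy--Schwarz inequality and then sum over $\fn_\infty$.

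The class $\theta=1$ occurs in \eqref{second} for $O(Y^{1/2})$ ideals, which accounts for the second term. For $\theta\ne1$, the conductor of $\chi_\theta$ has norm $O(Y^4)$. In the Hadamard formula for $L'/L$ \cite[Theorem~5.6]{IK}, the zeros contribute positively at real $s>1$. Thus $(L'/L)(s,\chi_\theta)\ge-C\log Y$ for $1<s\le3$. Since $\Pi_\theta(y)\asymp L(1+1/\log y,\chi_\theta)$, it follows that $\Pi_\theta(V)\ll\Pi_\theta(Y_0)$ with $Y_0:=\min(V,Y)$. Moreover,
\begin{equation}\label{expand}
\Pi_\theta(Y_0)^2(\log Y_0)^2\asymp\prod_{\N\fp\le Y_0,\ \fp\nmid2}\Big(1+\frac{2\varrho_\theta(\fp)}{\N\fp}\Big)
\ll\sum_{\N\fd\le Y_0}\frac{d(\fd)\varrho_\theta(\fd)}{\N\fd},
\end{equation}
where $\fd$ runs over squarefree ideals prime to $2$ and $d$ is the divisor function. For the last inequality, restrict the product to $\N\fp\le Y_0^{c}$, at a bounded cost. If $c$ is small, the weighted mean of $\log\N\fd$ in its expansion is at most $\frac12\log Y_0$, so at least half of the mass comes from $\N\fd\le Y_0$.

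Now fix the class of $\fa$ and an ideal $\fb$ in the inverse class. Then $\fa\fb=y\mathcal O_K$ for some $y$ whose conjugates are all $O(Y^{1/n})$, and $\theta=\theta'y$ with $\theta'\in\Theta(\fc\fb)$. We have
\[
\varrho_\theta(\fp)=1+\chi_{\theta'}(\fp)\Big(\frac y\fp\Big)\quad(\fp\nmid 2y),\qquad\varrho_\theta(\fp)\le2\quad(\fp\mid y).
\]
This majorant has mean $1+1/\N\fp$ over $y$ modulo $\fp$. For $\N\fd\le Y$, each class modulo $\fd$ contains $O(Y/\N\fd)$ of our elements $y$. Hence
\[
\sum_y\varrho_{\theta'y}(\fd)\ll Y\prod_{\fp\mid\fd}(1+1/\N\fp).
\]
Inserting this in \eqref{expand} proves \eqref{second}.
\end{proof}

\subsection{Mean values of Hecke characters}

Embed $\R_{>0}$ diagonally at the infinite places. Let $\cX$ be the group of characters of the compact group $\A^*/K^*\R_{>0}$. For $\chi\in\cX$ with $\chi\ne1$, the function $L(s,\chi)$ is entire. We denote the conductor by $\ff_\chi$. At an infinite place we write $\chi_w(x)=(x/|x|)^{m_w}|x|^{iy_w}$, with $m_w\in\{0,1\}$ if $w$ is real, and we put
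\[
R_\chi:=1+\max_{w\mid\infty}(|m_w|+|y_w|),\qquad
\cL(\chi):=\int_\R\frac{|L(\frac12+iy,\chi)|}{(1+|y|)^{2n+2}}\,dy=\cL(\overline\chi).
\]
Estimates of the following kind are classical \cite{Hu,Du}. We prove the form that we need.

\begin{lemma}\label{moments}
Let $R\ge1$. Let $\mathcal F$ be the set of $\chi\in\cX$ with $R_\chi\le R$ that satisfy one of the following conditions:
\[
\text{\rm(a)}\quad\ff_\chi\mid\fq,\qquad\qquad\text{\rm(b)}\quad\N\ff_\chi\le Q.
\]
Put $(Z,k):=(\N\fq,4)$ in case {\rm(a)} and $(Z,k):=(Q^2,6)$ in case {\rm(b)}. Then
\begin{align}
\sum_{\chi\in\mathcal F}\Big|\sum_{\N\fa\le M}c(\fa)\chi(\fa)\Big|^2&\ll(M+ZR^n)^{1+\eps}\sum_\fa|c(\fa)|^2,\label{LS}\\
\sum_{\chi\in\mathcal F}\cL(\chi)^k&\ll Z^{1+\eps}R^{2n}.\label{mom}
\end{align}
\end{lemma}

\begin{proof}
We have $\#\mathcal F\ll ZR^n$, and the least common multiple of any two conductors has norm at most $Z$. Put $Z':=(M+ZR^n)^{1+\eps}$. We may suppose that $c$ is supported on $M_0/2<\N\fa\le M_0$ with $M_0\le M$. Take $\lfloor1/\eps\rfloor+1$ primes whose norms are at least $Z'/M_0$ and $O_\eps(Z'/M_0)$. Each conductor is prime to one of them, say $\fp$, and multiplying the inner sum by $\chi(\fp)$ preserves its modulus. We may thus suppose that $c$ is supported on $\N\fa\asymp Z'$.

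By duality, it suffices to estimate the sums $\sum_\fa\chi(\fa)\overline{\chi'(\fa)}W(\N\fa/Z')$, where $W\in C_c^\infty(\R_{>0})$ is a majorant of this range. They are $O(Z')$ for $\chi=\chi'$. Otherwise the associated Dirichlet series is entire. By the functional equation, it is $O_A\big((ZR^n(1+|s|)^n)^{A+1}\big)$ on $\Re s=-A$, including the omitted Euler factors. Mellin inversion with $A\ge1/\eps$ shows that these sums are $O(1)$. This proves \eqref{LS}.

The analytic conductor of $L(\frac12+iy,\chi)$ is $O(C)$, where $C:=\N\fq\,R^n(1+|y|)^n$ in case (a) and $C:=QR^n(1+|y|)^n$ in case (b). The approximate functional equation \cite[\S5.2]{IK} gives
\[
L(\tfrac12+iy,\chi)\ll C^\eps+C^\eps\int_\R\Big|\sum_{\N\fa\le C^{1/2+\eps}}\frac{\chi(\fa)}{\N\fa^{1/2+\eps+i(y+y')}}\Big|e^{-|y'|}\,dy'.
\]
We apply \eqref{LS} to the square of this polynomial in case (a), and to its cube in case (b). H\"older's inequality then yields \eqref{mom}.
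\end{proof}

The number of $\chi\in\cX$ with $\chi^2=1$ and $\ff_\chi\mid\fq$ is $O(\N\fq^\eps)$, and they satisfy $R_\chi\le2$. For these characters we put $M_\chi(Y):=\max_{y\le Y}|\sum_{\N\fa\le y}\chi(\fa)|$.

\begin{lemma}\label{quad}
For every integer $k\ge1$ there is $\delta>0$ such that
\[
\sum_{\substack{\chi^2=1,\ \chi\ne1\\ \N\ff_\chi\le Y^{k/2}}}\frac{M_\chi(Y)}{\N\ff_\chi}\ll_kY^{1-\delta}\qquad(Y\ge2).
\]
\end{lemma}

\begin{proof}
Consider the $O(F^{1+\eps})$ characters with $F/2<\N\ff_\chi\le F$. Landau's form of the P\'olya--Vinogradov inequality \cite{La} implies $M_\chi(Y)\ll FY^{1-1/n}$. On the other hand,
\[
M_\chi(Y)\ll\int_{-1/2}^{1/2}\Big|\sum_{\N\fa\le Y}\chi(\fa)e^{2\pi i\vartheta\N\fa}\Big|\min(Y,|\vartheta|^{-1})\,d\vartheta.
\]
Applying \eqref{LS} to the $k$-th power of the inner sum, we get $\sum_\chi M_\chi(Y)^{2k}\ll Y^{2k+\eps}$. By H\"older's inequality, our characters therefore contribute
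\[
\ll Y^{1+\eps}\min\big(FY^{-1/n},F^{-1/(2k)}\big)\le Y^{1+\eps-1/(4kn)}.\qedhere
\]
\end{proof}

\section{First counting method}

\subsection{Preliminaries}

Let $X_0$ be the smooth complete toric surface whose eight rays are generated by
\[
\pm\rho_1=\pm(1,0),\quad\pm\rho_2=\pm(0,1),\quad\pm\rho_3=\pm(1,1),\quad\pm\rho_4=\pm(1,-1).
\]
The letter $\rho$ runs over these eight vectors, and $D_\rho$ is the corresponding boundary curve. Blow up $X_0$ at $t=(1,1)$, and let $E_1$ be the exceptional curve. On the blow-up, the rational anticanonical section $t_1t_2\,\partial_{t_1}\wedge\partial_{t_2}$ has divisor $\sum D_\rho-E_1$. Its products with the four functions in \eqref{param} are regular and have no common zero. Thus \eqref{param} extends to a crepant birational morphism onto $S$, and the blow-up is $X$.

The $(-2)$-curves $D_{\pm\rho_1},D_{\pm\rho_2}$ are contracted to the nodes. Let $C_1,C_2,E_2,E_3$ be the strict transforms of the curves $t_1=1$, $t_2=1$, $t_1t_2=1$, $t_1=t_2$. The nine lines are the images of $D_{\pm\rho_3}$, $D_{\pm\rho_4}$, $C_1,C_2,E_1,E_2,E_3$. These thirteen negative curves generate the effective cone \cite[\S3]{DJT}. The $E_j$ map to the lines $x_1+x_i=x_k+x_l=0$, so the automorphism $\sigma$ that permutes $x_2,x_3,x_4$ cyclically also permutes $E_1,E_2,E_3$ cyclically.

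For $u=((u_\rho)_\rho,u_0)\in\R^9$, put
\[
\beta(u):=\sum_\rho u_\rho\rho,\qquad\ell(u):=\sum_\rho u_\rho-u_0,\qquad p_j:=u_{\rho_j}+u_{-\rho_j}.
\]
The coordinates $u_\rho=u(D_\rho)$ and $u_0=u(E_1)$ identify $\cV$ with $\ker\beta$, and its integral lattice with $\Z^9\cap\ker\beta$. On $\cV$ we have $u(-K_X)=\ell(u)$. The divisors of $t_1-1$, $t_2-1$ and $t_1t_2^{\pm1}-1$ give
\begin{equation}\label{forms}
\begin{aligned}
u(C_1)&=\tfrac12(p_1+p_3+p_4)-u_0,&\quad u(C_2)&=\tfrac12(p_2+p_3+p_4)-u_0,\\
u(E_2)&=\tfrac12(p_1+p_2+2p_3)-u_0,&u(E_3)&=\tfrac12(p_1+p_2+2p_4)-u_0.
\end{aligned}
\end{equation}
Let $\cP_1$ be the part of $\cP$ where $u(E_1)\le\min(u(E_2),u(E_3))$.

Let $t\in U(K)$. At each place there is a unique expression
\[
(\nu_w(t_1),\nu_w(t_2))=\sum_\rho a_{\rho,w}\,\rho
\]
in non-negative integers that vanish outside some pair of adjacent rays. It satisfies $\sum_\rho a_{\rho,w}=\max_i|\nu_w(t_i)|$. We define
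\[
\fn_\rho:=\prod_ww^{a_{\rho,w}},\qquad\fm_j:=\fn_{\rho_j}/\fn_{-\rho_j},\qquad
\fg:=\prod_ww^{g_w},\quad g_w:=\max\big(0,\min_i\nu_w(t_i-1)\big).
\]
The divisor $\fm_j$ determines $\fn_{\pm\rho_j}$, and
\begin{equation}\label{factor}
(t_1)=\fm_1\fm_3\fm_4,\qquad(t_2)=\fm_2\fm_3\fm_4^{-1},\qquad t_1\equiv t_2\equiv1\pmod\fg.
\end{equation}
At a finite place we have
\begin{equation}\label{local}
\max\big(|t_1^{\pm1}-1|_w,|t_2^{\pm1}-1|_w\big)=q_w^{\sum_\rho a_{\rho,w}-g_w},
\end{equation}
and the same holds up to a bounded factor at an infinite place. The numbers $a_{\rho,w}\log q_w$ and $g_w\log q_w$ are the standard local heights for $D_\rho$ and $E_1$, up to bounded errors at the infinite places. Hence
\begin{equation}\label{weil}
\bh(t)=\big((\log\N\fn_\rho)_\rho,\log\N\fg\big)+O(1).
\end{equation}
Since $U$ avoids the thirteen negative curves, the value of $\bh(t)$ on each of them is bounded below.

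Put
\[
U_1:=\{t\in U(K):\ \N\fg(t)\le\min(\N\fg(\sigma t),\N\fg(\sigma^2t))\},
\]
so that $U(K)=U_1\cup\sigma U_1\cup\sigma^2U_1$. By functoriality of heights, the logarithms of these three norms are the three numbers $\bh(t)(E_j)$, up to $O(1)$.

A \emph{box} is a set of conditions $N_\rho\le\N\fn_\rho<2N_\rho$ and $V\le\N\fg<2V$, where $N_\rho,V\ge1$ are powers of $2$. We put
\begin{equation}\label{defP}
P_j:=N_{\rho_j}N_{-\rho_j},\qquad P:=P_1P_2P_3P_4.
\end{equation}
In a box we have $H\asymp P/V$. By \eqref{forms}, there is a constant $c>0$ such that every box meeting $U_1$ satisfies
\begin{equation}\label{sym}
P_1P_2P_3^2\ge(cV)^4,\qquad P_1P_2P_4^2\ge(cV)^4,\qquad\text{and hence}\quad P\ge(cV)^4.
\end{equation}

\begin{lemma}\label{box}
Mark one of the nine divisors $\fn_\rho,\fg$, and let $\fk$ be a non-negative power of a place. The number of $t\in U_1$ in a given box for which $\fk$ divides the marked divisor is
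\[
\ll\Delta\,\frac PV\Big(1+\frac{\log2V}{(P_1P_2)^{1/16}}\Big),\qquad
\Delta:=\frac1{\N\fk^{1/2}}+\frac1{(P_3P_4)^{1/12}}+\sum_{j=1}^4\min\Big(\frac{P_j}V,\frac V{P_j}\Big).
\]
\end{lemma}

By \eqref{sym}, the two cases below are exhaustive. In both we use the following consequence of Lemma~\ref{line}.

\smallskip\noindent
$(*)$ Suppose that $P_j\ge cV$. Suppose that $(x)$ is $\fm_j$ times a known divisor, up to a bounded factor at the infinite places, and that $x$ lies in a known class to a modulus of norm $\gg V$. Then $x$ takes $O(P_j/V)$ values. If the marked divisor is $\fn_{\pm\rho_j}$, we absorb $\fk^{\pm1}$ in the known divisor, and the bound becomes $O(1+P_j/(V\N\fk))=O(\Delta P_j/V)$.

\subsection{First case: $\max(P_1,P_2)\ge cV$}

Exchanging $t_1$ and $t_2$ if necessary, we suppose that $P_2\ge cV$. We first count the tuples $(t_1,\fm_1,\fm_3,\fm_4,\fg)$. Put $Z:=(P_1P_3P_4)^{1/2}$. The numerator $\fn_{\rho_1}\fn_{\rho_3}\fn_{\rho_4}$ and the denominator $\fn_{-\rho_1}\fn_{-\rho_3}\fn_{-\rho_4}$ of $(t_1)$ both have norm $\asymp h(t_1)\asymp Z$. Choose a factor $\fn_\rho$ of the first and a factor $\fn_{\rho'}$ of the second with $N_\rho$ and $N_{\rho'}$ maximal. Then
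\[
A:=N_\rho N_{\rho'}\gg Z^{2/3}.
\]

Since $t_1\ne1$, the numerator $\fz$ of $(t_1-1)$ has norm $\asymp h(t_1-1)\asymp Z$. It is divisible by $\fg$. Put $\fv:=\fg$ if $V\le Z^{1/2}$, and $\fv:=\fz/\fg$ otherwise. Then $t_1\equiv1\pmod\fv$ and
\[
\N\fv\asymp V':=\min(V,Z/V)\le Z^{1/2}.
\]
Fix $\fv$ and the four remaining factors of $(t_1)$, in $O(V'Z^2/A)$ ways. By Lemma~\ref{line}, there are $O(1+A/V')$ values of $t_1$, and each determines the tuple. The number of tuples is thus $O(Z^2)$.

We now take the mark into account. If it is on one of the four fixed factors, or on $\fg$ with $\fv=\fg$, the number of initial choices is divided by $\N\fk$. If it is on $\fn_\rho$ or $\fn_{\rho'}$, we replace $A$ by $A/\N\fk$ in Lemma~\ref{line}. If it is on $\fg$ with $\fv=\fz/\fg$, we use the modulus $\fv\fk$, which divides $\fz$. In each of these cases the number of tuples is
\[
\ll Z^2\big(\N\fk^{-1}+Z^{-1/6}\big)\ll\Delta Z^2.
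\]
Finally we count $t_2$ by \eqref{factor} and $(*)$ with $j=2$. This also covers a mark on $\fn_{\pm\rho_2}$. The total is $O(\Delta P/V)$.

\subsection{Second case: $\min(P_3,P_4)\ge cV$}

Put $r:=t_1t_2$. Up to a bounded factor at the infinite places, $(r)=\fm_1\fm_2\fm_3^2$. Fix $\fm_1$, $\fm_2$, $\fg$ and the class $\theta\in\Theta(\fm_1\fm_2)$ of $r$. Choose a representative $r_0$ of $\theta$ and write $r=r_0x^2$. Then $(x)$ is $\fm_3$ times a known divisor, again up to a bounded factor at the infinite places.

For $w\mid\fg$ we have $|r_0x^2-1|_w\le q_w^{-g_w}$. If $w\nmid2\infty$, Hensel's lemma shows that $r_0=\xi_w^{-2}$ for some $\xi_w\in K_w^*$, so that $\chi_\theta(w)=1$, and that $|\pm x/\xi_w-1|_w\le q_w^{-g_w}$ for one choice of sign. If $w\mid2\infty$, the last inequality holds with $g_w-C$ in place of $g_w$ when $g_w>C$, for a suitable constant $C$. When $g_w\le C$ we discard the condition. Thus $x$ lies in one of $O(\varrho_\theta(\fg))$ classes to a modulus of norm $\gg V$.

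By $(*)$, there are $O(\varrho_\theta(\fg)P_3/V)$ values of $r$. Each leaves $O(1)$ possibilities for $\fm_3$. By $(*)$ again, $t_1$ then takes $O(P_4/V)$ values, and $t_2=r/t_1$. A mark on $\fn_{\pm\rho_3}$ or $\fn_{\pm\rho_4}$ saves a factor $\Delta$.

It remains to sum $\varrho_\theta(\fg)$ over $\fm_1,\fm_2,\theta,\fg$. Let $Y$ be twice the largest of the four numbers $N_{\pm\rho_1},N_{\pm\rho_2}$, so that $Y\ge(P_1P_2)^{1/4}$. Fix the divisors corresponding to the other three, and apply Lemma~\ref{roots} with $\fc$ equal to their product. The sum is
\[
\ll VP_1P_2\big(1+(P_1P_2)^{-1/16}\log2V\big),
\]
with a further factor $\N\fk^{-1/2}$ if one of the five divisors summed here is marked. This completes the proof of Lemma~\ref{box}.\qed

\subsection{Summation over the boxes}

\begin{lemma}\label{upper}
Let $B\ge3$ and $\Lambda:=\log B$.
\begin{enumerate}
\item[\rm(i)] We have $\mathcal N(B)\ll B\Lambda^6$.
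\item[\rm(ii)] Let $f$ be a linear form on $\cV$ that is not a multiple of $\ell$, and let $\eta>0$. The number of $t\in U(K)$ with $H(t)\le B$ and $|f(\bh(t))|\le\eta\Lambda$ is $O_f((\eta+\Lambda^{-1})B\Lambda^6)$.
\item[\rm(iii)] The number of $t\in U_1$ with $H(t)\le B$ for which $w^k$ divides one of the $\fn_\rho$ or $\fg$ is $O((q_w^{-k/2}+\Lambda^{-1})B\Lambda^6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry it suffices to count points of $U_1$. By \eqref{weil} and \eqref{sym}, the vectors $((\log N_\rho)_\rho,\log V)$ of the relevant boxes have size $O(\Lambda)$ and lie within $O(1)$ of the seven-dimensional space $\cV$. Group the boxes into layers $P/V\asymp2^{-m}B$, with $m\ge0$. Each layer contains $O(\Lambda^6)$ boxes.

The five forms $u_{\pm\rho_1},u_{\pm\rho_2},\ell$ are independent on $\cV$. The sum of $(P_1P_2)^{-1/16}\log2V$ over a layer is therefore $O(\Lambda^3)$. If $f$ is not a multiple of $\ell$, a layer contains $O_f(\Lambda^5)$ boxes meeting a given unit interval of values of $f$. In particular, the terms of $\Delta$ other than the first have sum $O(\Lambda^5)$ over a layer. The three assertions follow from Lemma~\ref{box} on summing over $m$, with $\fk=1$ for (i) and (ii).
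\end{proof}

\section{Second counting method}

\subsection{Reduction to character sums}

Fix a finite set $\Sigma$ of places containing the infinite places and those where $F_w\ne1$. In this section all ideals, apart from conductors and the ideal $\fq_0$ below, are prime to $\Sigma$. In particular, $\fn_\rho(t)$ and $\fg(t)$ now denote the parts outside $\Sigma$ of the divisors defined above. We put
\[
u^\Sigma(t):=\big((\log\N\fn_\rho(t))_\rho,\log\N\fg(t)\big),\qquad\kappa_\Sigma:=\kappa\prod_{w\in\Sigma}\lambda_w.
\]
With $H_\Sigma:=\prod_{w\in\Sigma}H_w$, the identity \eqref{local} and the product formula give
\begin{equation}\label{exact}
H(t)=H_\Sigma(t)\,e^{\ell(u^\Sigma(t))},\qquad\beta(u^\Sigma(t))=(\log|t_1|_\Sigma,\log|t_2|_\Sigma).
\end{equation}

On $T(K_w)$ we use the Haar measure $d^\times t:=\lambda_w^{-2}dt_1dt_2/|t_1t_2|_w$. Let $\Phi\ge0$ be a smooth function with compact support in
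\[
T_\Sigma^\circ:=\prod_{w\in\Sigma}\big(T(K_w)\smallsetminus\{(1,1)\}\big),
\]
where smooth means locally constant at the finite places. The image of $\Phi\,d^\times t$ under the map $t\mapsto(\log|t_1|_\Sigma,\log|t_2|_\Sigma)$ has a density $\widetilde\Phi\in C_c^\infty(\R^2)$.

Fix functions $W_\rho\in C_c^\infty(\R)$. For $z\in\cV$, put $N_\rho:=e^{z_\rho}$ and $V:=e^{z_0}$, and keep the notation \eqref{defP}. We consider
\[
\mathcal S(\fv):=\sum_{\substack{t\in T(K)\\ t_1\equiv t_2\equiv1\ (\mathrm{mod}\ \fv)}}\Phi(t)\prod_\rho W_\rho(\log\N\fn_\rho(t)-z_\rho).
\]
With $b_w:=q_w^2+6q_w+1$, define
\begin{gather*}
c_0:=\frac{\kappa_\Sigma^8}{\kappa^2|d_K|}\prod_{w\notin\Sigma}\lambda_w^6\frac{b_w}{q_w^2},\qquad
\gamma(\fv):=\frac1{\N\fv^2}\prod_{w\mid\fv}\frac{q_w^2}{b_w},\\
I:=\int_{\R^8}\widetilde\Phi\Big(\sum_\rho u_\rho\rho\Big)\prod_\rho W_\rho(u_\rho-z_\rho)e^{u_\rho}\,du_\rho\ll P.
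\end{gather*}

\begin{lemma}\label{BV}
For each $\eta>0$ there is $\delta>0$ with the following property. If $P\ge2$, $\min_\rho N_\rho\ge P^\eta$ and $1\le Q\le P$, then
\[
\sum_{Q\le\N\fv<2Q}|\mathcal S(\fv)-c_0\gamma(\fv)I|\ll_\eta P^{1/2+\eps}\Big(Q+\max_jP_j^{1/2}\Big)+\frac{P^{1-\delta}}Q.
\]
\end{lemma}

Call a tuple of ideals $(\fn_\rho)$ \emph{admissible} if, for each prime, the $\rho$ for which it divides $\fn_\rho$ lie in a pair of adjacent rays. These tuples parametrise $\bigoplus_{w\notin\Sigma}T(K_w)/T(\mathcal O_w)$.

The summand of $\mathcal S(\fv)$, together with the congruence, is a smooth function of compact support on $T(\A)$. With our measures, the group of idele classes of norm one has volume $\kappa|d_K|^{1/2}$. For $\chi=(\chi_1,\chi_2)\in\cX^2$ and $\rho=(a,b)$, put $\chi_\rho:=\chi_1^a\chi_2^b$. The Poisson formula for $T(K)\subset T(\A)$ gives
\begin{equation}\label{poisson}
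\mathcal S(\fv)=\frac1{(2\pi\kappa)^2|d_K|\varphi(\fv)^2}\sum_{\substack{\chi\in\cX^2\\ \ff_{\chi_1},\ff_{\chi_2}\mid\fq_0\fv}}\int_{\R^2}\widehat\Phi(\chi,\tau)\,G(\chi,\tau)\,d\tau.
\end{equation}
Here $\varphi$ is Euler's function, $\fq_0$ is a fixed ideal supported on $\Sigma$, and
\begin{align*}
\widehat\Phi(\chi,\tau)&:=\int\Phi(t)\,\chi_1(t_1)\chi_2(t_2)\,|t_1|_\Sigma^{i\tau_1}|t_2|_\Sigma^{i\tau_2}\,d^\times t,\\
G(\chi,\tau)&:=\sum_{\substack{(\fn_\rho)\text{ admissible}\\ \text{prime to }\fv}}\ \prod_\rho\chi_\rho(\fn_\rho)\,\N\fn_\rho^{-i\langle\tau,\rho\rangle}\,W_\rho(\log\N\fn_\rho-z_\rho).
\end{align*}
Integration by parts shows that $\widehat\Phi(\chi,\tau)\ll_A(R_{\chi_1}+R_{\chi_2}+|\tau|)^{-A}$ for every $A$. In the error terms we may therefore suppose that $R_{\chi_1},R_{\chi_2},|\tau|\le R$ and accept a factor $R^{O(1)}$. We suppress this factor in what follows.

As in \cite{Sa}, we remove admissibility by M\"obius inversion. Write its indicator function as $\sum_{\fd_\rho\mid\fn_\rho}\mu^*(\fd)$, where $\fd=(\fd_\rho)$. The function $\mu^*$ is multiplicative, with bounded local factors. It is supported on tuples of squarefree ideals in which no prime divides exactly one component. Hence
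\begin{equation}\label{mu}
\sum_\fd|\mu^*(\fd)|\prod_\rho\N\fd_\rho^{-1/2-\eps}\ll1,\qquad
\sum_{\fd:\ \N\fd_\rho\ll P}|\mu^*(\fd)|\prod_{\rho\ne\rho_1}\N\fd_\rho^{-1}\ll P^\eps.
\end{equation}
We have $G=\sum_\fd\mu^*(\fd)\prod_\rho G_\rho(\fd_\rho)$, where $G_\rho(\fd_\rho)$ is the sum of the factor of index $\rho$ over the multiples of $\fd_\rho$ prime to $\fv$. This sum vanishes unless $\N\fd_\rho\ll N_\rho$, and it is trivially $O(N_\rho/\N\fd_\rho)$. If $\chi_\rho\ne1$, Mellin inversion on the line $\Re s=\frac12$ gives
\[
G_\rho(\fd_\rho)\ll P^\eps(N_\rho/\N\fd_\rho)^{1/2}\cL(\chi_\rho).
\]
Put $J:=\{j:\chi_{\rho_j}=1\}\subset\{1,2,3,4\}$. By \eqref{mu}, we obtain
\begin{equation}\label{G}
G(\chi,\tau)\ll P^{1/2+\eps}\prod_{j\in J}P_j^{1/2}\prod_{j\notin J}\cL(\chi_{\rho_j})^2.
\end{equation}
Any two of $\rho_1,\dots,\rho_4$ form a basis of $\Z^2$, except $\rho_3$ and $\rho_4$. So the following four cases are exhaustive.

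\subsection{First case: $J=\varnothing$}

By the Cauchy--Schwarz inequality,
\[
\sum_\chi\prod_{j=1}^4\cL(\chi_{\rho_j})^2\le\Big(\sum_\chi\cL(\chi_1)^4\cL(\chi_1\chi_2)^4\Big)^{1/2}\Big(\sum_\chi\cL(\chi_2)^4\cL(\chi_1\overline\chi_2)^4\Big)^{1/2}.
\]
The maps $\chi\mapsto(\chi_1,\chi_1\chi_2)$ and $\chi\mapsto(\chi_2,\chi_1\overline\chi_2)$ are injective. By Lemma~\ref{moments}(a), each sum on the right is therefore $O(Q^{2+\eps})$. By \eqref{G}, this case contributes $O(P^{1/2+\eps})$ to \eqref{poisson} for each $\fv$, and $O(QP^{1/2+\eps})$ in total.

\subsection{Second case: $J=\{j\}$}

Here $\chi$ is one of $(1,\psi)$, $(\psi,1)$, $(\psi,\overline\psi)$, $(\psi,\psi)$. The last product in \eqref{G} is at most $\cL(\psi)^6+\cL(\psi^2)^6$. On characters of conductor dividing $\fq_0\fv$, the map $\psi\mapsto\psi^2$ has fibres of size $O(Q^\eps)$. Moreover, a given $\psi$ occurs for $O(Q/\N\ff_\psi)$ moduli $\fv$. Applying Lemma~\ref{moments}(b) to dyadic ranges of the conductor, we find a total contribution
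\[
\ll\frac{P^{1/2+\eps}P_j^{1/2}}{Q}\sum_{\N\ff_\psi\ll Q}\frac{\cL(\psi)^6}{\N\ff_\psi}\ll P^{1/2+\eps}P_j^{1/2}.
\]

\subsection{Third case: $J=\{3,4\}$}

Now $\chi=(\psi,\psi)$ with $\psi^2=1$ and $\psi\ne1$. Removing the coprimality to $\fv$ and $\Sigma$ by M\"obius inversion, and summing by parts, we get $G_{\rho_1}(\fd_{\rho_1})\ll P^\eps M_\psi(CN_{\rho_1})$ for some constant $C\ge2$. We bound the other seven factors trivially and use the second estimate in \eqref{mu}. Since $Q\le N_{\rho_1}^{1/\eta}$, Lemma~\ref{quad} shows that the total contribution is
\[
\ll\frac{P^{1+\eps}}{QN_{\rho_1}}\sum_{\substack{\psi^2=1,\ \psi\ne1\\ \N\ff_\psi\ll Q}}\frac{M_\psi(CN_{\rho_1})}{\N\ff_\psi}\ll\frac{P^{1-\delta}}Q.
\]

\subsection{Fourth case: $\chi=(1,1)$}

By Fourier inversion in $\tau$, this term of \eqref{poisson} equals
\begin{equation}\label{principal}
\frac1{\kappa^2|d_K|\varphi(\fv)^2}\sum_{\substack{(\fn_\rho)\text{ admissible}\\ \text{prime to }\fv}}\widetilde\Phi\Big(\sum_\rho\rho\log\N\fn_\rho\Big)\prod_\rho W_\rho(\log\N\fn_\rho-z_\rho).
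\end{equation}
For all $y>0$, the number of ideals of norm at most $y$ that are prime to $\fv$ and $\Sigma$ is
\[
\kappa_\Sigma\frac{\varphi(\fv)}{\N\fv}\,y+O\big(P^\eps y^{1-1/(3n)}\big).
\]
The weight in \eqref{principal} has bounded derivatives in the variables $\log\N\fn_\rho$. We insert $\mu^*$ and sum by parts in each variable in turn. By \eqref{mu}, the sum in \eqref{principal} is
\[
\Big(\kappa_\Sigma\frac{\varphi(\fv)}{\N\fv}\Big)^8I\sum_{\fd\text{ prime to }\fv}\frac{\mu^*(\fd)}{\prod_\rho\N\fd_\rho}+O\big(P^{1+\eps-\eta/(3n)}\big).
\]
The fan has eight rays and eight two-dimensional cones. The Euler factor of the sum over $\fd$ at $w\nmid\fv$ is therefore
\[
\lambda_w^8\Big(1+\frac8{q_w-1}+\frac8{(q_w-1)^2}\Big)=\lambda_w^6\frac{b_w}{q_w^2}.
\]
Thus \eqref{principal} equals $c_0\gamma(\fv)I+O(P^{1-\delta}Q^{-2})$. This completes the proof of Lemma~\ref{BV}.\qed

\subsection{Summation over the greatest common divisor}

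Let $\cP_1^\circ$ be the interior of $\cP_1$ in the hyperplane $\ell=1$ of $\cV$, and put
\[
c_1:=\frac{\kappa_\Sigma^9}{\kappa^2|d_K|}\prod_{w\notin\Sigma}\lambda_w^7\Big(1+\frac7{q_w}+\frac1{q_w^2}\Big).
\]

\begin{lemma}\label{locallimit}
Let $W\in C_c(\R^9)$ and let $\mathcal K\subset\cP_1^\circ$ be compact. As $\Lambda\to\infty$, we have, uniformly for $z\in\Lambda\mathcal K$,
\[
e^{-\Lambda}\sum_{t\in U(K)}\Phi(t)\,W(u^\Sigma(t)-z)\longrightarrow c_1\int_{\R^9}W(u)\,\widetilde\Phi(\beta(u))\,e^{\ell(u)}\,du.
\]
\end{lemma}

\begin{proof}
Since $\Phi\ge0$, uniform approximation reduces us to the case $W(u)=W_0(u_0)\prod_\rho W_\rho(u_\rho)$ with smooth factors. We have $P/V=e^\Lambda$.

On $\mathcal K$, the values of $u$ on the thirteen negative curves and the differences $u(E_2)-u(E_1)$, $u(E_3)-u(E_1)$ are bounded away from zero. We use \eqref{forms}, together with $P/P_3\ge(P_1P_2P_4^2)^{1/2}$ and $P/P_4\ge(P_1P_2P_3^2)^{1/2}$. These show that, for some $\eta>0$ depending on $\mathcal K$,
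\begin{equation}\label{room}
\min(N_\rho,V)\ge P^\eta,\qquad V\le P^{1/4-\eta},\qquad V^2P_j\le P^{1-2\eta}\quad(1\le j\le4).
\end{equation}
For large $\Lambda$, every $t\in T(K)$ in the support of the weights has $\fn_\rho(t)\ne1$ for all $\rho$. Such a point lies in $U(K)$. By M\"obius inversion, our sum is therefore
\[
\sum_\fg W_0(\log\N\fg-z_0)\sum_\fe\mu(\fe)\,\mathcal S(\fg\fe).
\]

Consider the terms with $\N\fe>P^\eta$. By \eqref{exact}, a point counted in them has $H(t)\ll P^{1-\eta}/V$. Since $H(t)\gg1$, it also has $\N\fg(t)\ll P$, so it is counted $O(P^\eps)$ times. By Lemma~\ref{upper}(i), these terms contribute $o(P/V)$.

To the other terms we apply Lemma~\ref{BV}, with $V\ll Q\ll VP^\eta$. Each modulus occurs $O(P^\eps)$ times, and \eqref{room} shows that the total error is $o(P/V)$. We complete the sum over $\fe$ at a cost of $O(P^{1-\eta}/V)$. This leaves
\[
c_0I\sum_\fg\frac{\gamma^*(\fg)}{\N\fg^2}\,W_0(\log\N\fg-z_0),\qquad
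\gamma^*(\fg):=\prod_{w\notin\Sigma,\ w\nmid\fg}\Big(1-\frac1{b_w}\Big)\prod_{w\mid\fg}\frac{q_w^2-1}{b_w}.
\]
The function $\gamma^*$ is a constant times a multiplicative function equal to $1+O(1/q_w)$ at the powers of $w$. By the usual convolution argument, it has the mean value
\[
\kappa_\Sigma\prod_{w\notin\Sigma}\Big(\lambda_w\frac{b_w-1}{b_w}+\frac{q_w^2-1}{q_wb_w}\Big)
=\kappa_\Sigma\prod_{w\notin\Sigma}\lambda_w\frac{b_w+q_w}{b_w}=\frac{c_1}{c_0}.
\]
Partial summation now gives $c_1I\int W_0(u_0-z_0)e^{-u_0}du_0+o(P/V)$. The lemma follows on translating by $z$, because $\beta(z)=0$ and $\ell(z)=\Lambda$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{equi}}

Put $\Lambda:=\log B$. Choose a linear map $y:\R^9\to\R^6$ such that $(\beta,\ell,y)$ has determinant $\pm1$. We use $y$ to identify the hyperplane $\ell=1$ of $\cV$ with $\R^6$. Since $\beta$ maps $\Z^9$ onto $\Z^2$, the Leray measure $dz$ becomes Lebesgue measure.

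Let $f\in C_c(\R)$ and $\Psi\in C_c(\cP_1^\circ)$. We apply Lemma~\ref{locallimit} with
\[
W(u):=f_1(\beta(u))\,f(\ell(u))\,f_2(y(u)).
\]
Here $f_1,f_2$ are continuous with compact support, $\int f_2=1$, and $f_1(\beta(u^\Sigma(t)))=1$ whenever $\Phi(t)\ne0$. The last condition can be met by \eqref{exact}. We multiply by $\Psi(y(z)/\Lambda)$ and integrate over $z\in\Lambda\cP_1$. On the support of $\Phi$ we have $u^\Sigma(t)=\bh(t)+O(1)$, and only $O(B\Lambda^6)$ points occur, by Lemma~\ref{upper}(i). The uniform continuity of $\Psi$ thus gives
\[
\frac1{B\Lambda^6}\sum_{t\in U(K)}\Phi(t)\,f\big(\ell(u^\Sigma(t))-\Lambda\big)\,\Psi\Big(\frac{y(\bh(t))}\Lambda\Big)
\longrightarrow c_1\int\Phi\,d^\times t\int_\R f(s)e^s\,ds\int\Psi\,dz.
\]
For large $B$, all the points contributing to this sum belong to $U_1$.

Let $m_B$ be the measure that gives mass $1/(B\Lambda^6)$ to each point
\[
\big(t,\ \log(H(t)/B),\ y(\bh(t))/\Lambda\big)\qquad(t\in U_1).
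\]
By \eqref{exact} and the last limit, $m_B$ converges vaguely on $\Omega:=T_\Sigma^\circ\times\R\times\cP_1^\circ$ to
\[
\omega_\Sigma\otimes e^sds\otimes dz,\qquad\omega_\Sigma:=c_1H_\Sigma^{-1}\,d^\times t.
\]
The definitions of $c_1$ and $d^\times t$ show that $\omega_\Sigma$ is the image of $\omega$ on $\prod_{w\in\Sigma}X(K_w)$.

We restrict these measures to $s\le0$ and check that no mass escapes from $\Omega$. In the following estimates we take the upper limit as $B\to\infty$.
\begin{itemize}
\item By Lemma~\ref{upper}(i), the region $s<-k$ has mass $O(e^{-k})$.
\item By Lemma~\ref{upper}(iii), outside a set of mass $O_\Sigma(2^{-k/2})$, we have $a_{\rho,w}<k$ and $g_w<k$ for all $\rho$ and all $w\in\Sigma$. This confines $t$ to a compact subset of $T_\Sigma^\circ$.
\item The fifteen linear forms defining $\cP_1$ are bounded below on $\bh(U_1)$, and none is a multiple of $\ell$. By Lemma~\ref{upper}(ii), they all exceed $\eta\Lambda$ outside a set of mass $O(\eta)$. For $-k\le s\le0$, this confines the last coordinate to a compact subset of $\cP_1^\circ$.
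\end{itemize}
The limit measure gives no mass to $s=0$. Hence the restrictions converge against all bounded continuous functions. We have $\int_{-\infty}^0e^sds=1$, and $\ell(\bh(t))/\Lambda\to1$ uniformly for bounded $s$. It follows that
\begin{equation}\label{third}
\frac1{B\Lambda^6}\sum_{\substack{t\in U_1\\H(t)\le B}}\Phi(t)\,\Psi\Big(\frac{\bh(t)}\Lambda\Big)\longrightarrow\int_{X(\A)}\Phi\,d\omega\int_{\cP_1}\Psi\,dz
\end{equation}
for every bounded continuous $\Psi$ on $\cV$ and every continuous $\Phi$ on $\prod_{w\in\Sigma}X(K_w)$. As $\Sigma$ may be taken arbitrarily large, uniform approximation extends \eqref{third} to every continuous $\Phi$ on $X(\A)$.

Formula \eqref{third} holds for every adelic metric, and Peyre's measure is compatible with automorphisms. Applying it to the metrics pulled back by $\sigma$ and $\sigma^2$, we obtain the same formula for $\sigma U_1$ and $\sigma^2U_1$, with $\sigma\cP_1$ and $\sigma^2\cP_1$ in place of $\cP_1$. These three polytopes cover $\cP$, and their intersections have measure zero.

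The three sets $\sigma^iU_1$ cover $U(K)$. A point in two of them satisfies $\bh(t)(E_i-E_j)=O(1)$ for some $i\ne j$. By Lemma~\ref{upper}(ii), there are $O(B\Lambda^5)$ such points of height at most $B$. Adding the three formulas proves Theorem~\ref{equi}. The choice $\Phi=\Psi=1$ gives Theorem~\ref{main}.\qed

\end{document}
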